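\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}

\title[CLAMPED PLATES IN WEIGHTED MANIFOLDS]{A SHARP RAYLEIGH INEQUALITY FOR CLAMPED PLATES\\ UNDER POSITIVE BAKRY--\'EMERY CURVATURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a complete weighted manifold $(M,g,e^{-\phi}d\mathrm{vol})$ of total mass one with $\Ric+\nabla^2\phi\ge g$, the fundamental tone of a clamped plate is at least that of the Gaussian half-line of the same measure, with equality only for half-spaces in a product with a Gaussian line. This holds in every dimension and for every volume, under any tension and under any compression below the buckling load of the half-line.
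\end{abstract}

\maketitle

\section{Introduction}

Rayleigh's conjecture states that balls have the least fundamental tone among clamped plates of a given volume. Building on work of Talenti \cite{Talenti}, it was proved by Nadirashvili \cite{Nadirashvili} in $\R^2$ and by Ashbaugh--Benguria \cite{AshbaughBenguria} in $\R^2$ and $\R^3$. Proofs in higher dimensions have recently appeared in the preprints \cite{DaiSunZhang,Suragan,Six}. For compact manifolds with $\Ric\ge(n-1)g$, Krist\'aly \cite{Kristaly} proved the comparison with spherical caps for $n=2,3$, and for sufficiently large plates when $n\ge4$.

The dimension-free form of this curvature condition is
\begin{equation}\label{eq:curvature}
\Ric_\phi:=\Ric+\nabla^2\phi\ge g,
\end{equation}
where $(M^n,g)$ is a Riemannian manifold, $\phi$ is smooth, and $d\mu=e^{-\phi}d\mathrm{vol}$ is a probability measure. The model is the real line with the standard Gaussian measure $\gamma$. Bakry--Ledoux \cite{BakryLedoux} showed that under \eqref{eq:curvature} the weighted perimeter of a set is at least that of the Gaussian half-line of the same measure. By rearrangement, as in Ehrhard \cite{Ehrhard}, the same comparison holds for the first Dirichlet eigenvalue of the weighted Laplacian
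\[
\Delta_\phi=\Delta-\langle\nabla\phi,\nabla\,\cdot\,\rangle .
\]

Much less is known for $\Delta_\phi^2$. In Gauss space itself, Chasman--Langford \cite{ChasmanLangford} studied the analogue of Rayleigh's conjecture. They bounded the tone of a plate from below by a constant times the tone of the half-space of the same measure, and found numerically that the constant is at least $0.91$. The recent account of Bucur--Laugesen \cite{BucurLaugesen} still records only this non-sharp bound. We know of no sharp result for plates under \eqref{eq:curvature}.

In this paper we prove the sharp comparison for all weighted manifolds satisfying \eqref{eq:curvature}. For an open set $\Omega\subset M$, $\tau\in\R$ and $1\le q\le2$, put
\[
E_\tau(u)=\int_M\bigl((\Delta_\phi u)^2+\tau|\nabla u|^2\bigr)d\mu,
\qquad
\Gamma_{\tau,q}(\Omega)=\inf_{0\ne u\in C_c^\infty(\Omega)}\frac{E_\tau(u)}{\|u\|_{L^q(\mu)}^2}.
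\]
Thus $\Gamma_{\tau,2}(\Omega)$ is the fundamental tone of the clamped plate, under tension if $\tau>0$ and under compression if $\tau<0$. The reciprocal of $\Gamma_{0,1}(\Omega)$ plays the role of the torsional rigidity. For $0<v<1$, let $J_v=(a,\infty)$ be the half-line with $\gamma(J_v)=v$, and let
\[
\lambda(v)=\inf_{0\ne W\in C_c^\infty(J_v)}\frac{\int W'^2\,d\gamma}{\int W^2\,d\gamma}.
\]
The quantity $\Gamma_{\tau,q}(J_v)$ is always computed in $(\R,\gamma)$.

\begin{theorem}\label{thm:main}
Let $(M,g,\mu)$ be a complete connected weighted manifold without boundary, with $\mu(M)=1$ and $\Ric_\phi\ge g$. Let $\Omega\subset M$ be open with $\mu(\Omega)=v\in(0,1)$. Then for $1\le q\le2$ and $\tau>-1-\lambda(v)$,
\begin{equation}\label{eq:main}
\Gamma_{\tau,q}(\Omega)\ge\Gamma_{\tau,q}(J_v)>0.
\end{equation}
If $\Gamma_{\tau,q}(\Omega)=\Gamma_{\tau,q}(J_v)$, then $(M,g,\mu)$ is isometric to a product $(\R\times M',dt^2+g',\gamma\otimes\mu')$, and $\Omega$ agrees with $J_v\times M'$ up to a null set. Conversely, $J_v\times M'$ gives equality in every such product.
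\end{theorem}

The number $1+\lambda(v)$ is the buckling load of $J_v$, and for $\tau<-1-\lambda(v)$ the energy takes negative values on $J_v$. The theorem applies to every probability measure $e^{-\phi}dx$ on $\R^n$ with $\nabla^2\phi\ge\mathrm{Id}$. In Gauss space it shows that the constant of \cite{ChasmanLangford} can be taken to be $1$. After scaling, it also gives
\[
\Gamma_{0,2}(\Omega)\ge(n-1)^2\,\Gamma_{0,2}(J_v)
\]
for a plate of volume fraction $v$ in a closed manifold with $\Ric\ge(n-1)g$. We do not obtain the finer comparison with spherical caps in a fixed dimension.

The same method gives sharp Poincar\'e inequalities of every order.

\begin{theorem}\label{thm:higher}
Let $M$ and $\Omega$ be as in Theorem \ref{thm:main}, let $k\ge1$ be an integer, and let $1\le p<\infty$. Then every $u\in C_c^\infty(\Omega)$ satisfies
\[
\int_M|\nabla^ku|^p\,d\mu\ge C_{k,p}(v)\int_M|u|^p\,d\mu,
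\qquad
C_{k,p}(v):=\inf_{0\ne U\in C_c^\infty(J_v)}\frac{\int|U^{(k)}|^p\,d\gamma}{\int|U|^p\,d\gamma}.
\]
The constant is optimal for half-spaces in Gauss space.
\end{theorem}

Let us describe the argument. The approach of \cite{Talenti,AshbaughBenguria,Kristaly,ChasmanLangford} rearranges the Laplacian of $u$ separately on $\{u>0\}$ and $\{u<0\}$. It ends with a problem on two model domains, whose minimum can be smaller than the conjectured one. We work with the pair $(u,w)$, where $w=|\nabla u|$. The Bochner formula gives
\[
E_\tau(u)\ge\int_M\bigl(|\nabla w|^2+(1+\tau)w^2\bigr)d\mu ,
\]
with equality on the half-line. After this step we keep only the constraint $|\nabla u|\le w$. The resulting problem is of first order and does not see the sign of $u$. It also passes to geodesics, so Klartag's needle decomposition \cite{Klartag} reduces it to one dimension.

If the plate meets a needle in an interval that reaches one end of the needle, a contraction from the Gaussian line gives the sharp bound. This comparison is not available for an interval that is clamped at both ends. The main observation is that such an interval can be cut into two pieces, each of which lies at the end of a shorter needle and fills exactly the fraction $v$ of it. No boundary condition is needed at the cut.

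The use of volume-balanced cuts goes back to Payne--Weinberger \cite{PayneWeinberger}. Sharp first-order inequalities were derived from needles in \cite{Klartag,CavallettiMondino}. For the equality case we use the way Ohta--Takatsu \cite{OhtaTakatsu} pass from Gaussian needles to equality in the Poincar\'e inequality, and the splitting argument of Cheng--Zhou \cite{ChengZhou}.

Section \ref{sec:preliminaries} collects the Bochner formula, the needle decomposition and two facts in dimension one. Section \ref{sec:proof} contains the proofs of Theorems \ref{thm:main} and \ref{thm:higher}. The existence of a minimizer, which is needed only for the equality case, is shown in Appendix \ref{app:existence}.

\section{Preliminaries for weighted manifolds}\label{sec:preliminaries}

From now on $(M,g,\mu)$, $\Omega$, $v$, $q$ and $\tau$ are as in Theorem \ref{thm:main}. We write
\[
J_v=(a,\infty),\qquad \kappa:=1+\tau>-\lambda(v),\qquad \Gamma:=\Gamma_{\tau,q}(J_v).
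\]

We use the following standard facts, see \cite{BakryEmery,BakryGentilLedoux}. Under \eqref{eq:curvature}, Lipschitz functions have finite moments of all orders, and
\begin{align}
\int_Mh^2\,d\mu&\le\int_M|\nabla h|^2\,d\mu
&&\text{if }\int_Mh\,d\mu=0,\label{eq:Poincare}\\
\int_Mh^2\log h^2\,d\mu&\le2\int_M|\nabla h|^2\,d\mu
&&\text{if }\int_Mh^2\,d\mu=1.\label{eq:LSI}
\end{align}
On any complete weighted manifold, $\Delta_\phi$ is essentially self-adjoint on $C_c^\infty$.

The Bochner formula reads
\begin{equation}\label{eq:Bochner}
\frac12\Delta_\phi|\nabla u|^2=|\nabla^2u|^2+\langle\nabla u,\nabla\Delta_\phi u\rangle+\Ric_\phi(\nabla u,\nabla u).
\end{equation}
Let $H^2_0(\Omega)$ be the completion of $C_c^\infty(\Omega)$ in the norm given by
\[
\|u\|_{H^2}^2=\int_M\bigl(u^2+|\nabla u|^2+(\Delta_\phi u)^2\bigr)d\mu .
\]

\begin{lemma}[Lower bound for the energy]\label{lem:energy}
Convergence in $H^2_0(\Omega)$ implies convergence of the Hessians in $L^2(\mu)$. Every $u\in H_0^2(\Omega)$ satisfies
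\begin{equation}\label{eq:energy}
E_\tau(u)\ge\int_M\bigl(|\nabla^2u|^2+\kappa|\nabla u|^2\bigr)d\mu .
\end{equation}
In $(\R,\gamma)$, \eqref{eq:energy} is an identity.
\end{lemma}

\begin{proof}
For $u\in C_c^\infty(\Omega)$, integrating \eqref{eq:Bochner} gives
\[
\int_M(\Delta_\phi u)^2\,d\mu=\int_M\bigl(|\nabla^2u|^2+\Ric_\phi(\nabla u,\nabla u)\bigr)d\mu .
\]
Now use \eqref{eq:curvature}, which is an equality in $(\R,\gamma)$, and pass to the completion.
\end{proof}

A \emph{needle} is a probability measure $m=e^{-\Psi}dt$ on an open interval $A\subset\R$, where $\Psi$ is smooth and $\Psi''\ge1$. It is \emph{Gaussian} if $A=\R$ and $m$ is a translate of $\gamma$. The reflection of a needle is a needle, and so is its normalized restriction to an open subinterval.

\begin{theorem}[Klartag {\cite[Theorems 1.2, 1.4 and 1.5]{Klartag}}]\label{thm:needle}
Let $S\subset M$ be a Borel set with $\mu(S)=s\in(0,1)$. There exist a $1$-Lipschitz function $h:M\to\R$, a probability space $(\mathcal Q,\nu)$ and, for $\nu$-almost every $\alpha\in\mathcal Q$, a needle $m_\alpha$ on an interval $A_\alpha$ and a unit speed geodesic $c_\alpha:A_\alpha\to M$, such that
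\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\int_MF\,d\mu=\int_{\mathcal Q}\int_{A_\alpha}F\circ c_\alpha\,dm_\alpha\,d\nu(\alpha)$ for every Borel function $F\ge0$;
\item $m_\alpha(c_\alpha^{-1}(S))=s$;
\item $h(c_\alpha(t))=t$ for all $t\in A_\alpha$.
\end{enumerate}
\end{theorem}

This is Klartag's theorem for the function $\mathbf 1_S-s$. That function has mean zero and vanishes nowhere, so the needles cover almost all of $M$. The required first moment is finite by \eqref{eq:curvature}. If $n=1$, then $M=\R$ is itself a needle.

The next lemma is the one-dimensional case of Caffarelli's contraction theorem \cite{Caffarelli}. We give the proof because we need the case of equality.

\begin{lemma}[Contraction]\label{lem:contraction}
Let $m$ be a needle on $A$, and let $T:\R\to A$ be the increasing diffeomorphism that pushes $\gamma$ forward to $m$. Then $T'\le1$. If $T'=1$ at some point, then $m$ is Gaussian.
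\end{lemma}

\begin{proof}
For $0<r<1$, let $I(r)$ and $K(r)$ be the densities of $\gamma$ and $m$ at their $r$-quantiles. Then
\[
II''=-1,\qquad KK''=-\Psi''\le-1,\qquad T'(t)=\frac{I(r)}{K(r)}\quad\text{for }r=\gamma((-\infty,t)).
\]
Hence $D=K-I$ satisfies
\[
D''\le\frac1I-\frac1K=\frac{D}{IK}.
\]
So $D$ has no negative interior minimum. Since $K>0$ and $I$ tends to zero at both endpoints, $D\ge0$. If $D$ vanishes at one point, then $D\equiv0$ by the strong maximum principle, and $T$ is a translation.
\end{proof}

\begin{lemma}[The half-line]\label{lem:halfline}
We have $\Gamma>0$. Let $W$ be locally absolutely continuous on $[a,\infty)$, with $W(a)=0$ and $W,W'\in L^2(J_v,\gamma)$, and put $U(t)=\int_a^tW$. Then
\begin{equation}\label{eq:halfline}
\int_{J_v}\bigl(W'^2+\kappa W^2\bigr)d\gamma\ge\Gamma\Bigl(\int_{J_v}|U|^q\,d\gamma\Bigr)^{2/q}.
\end{equation}
If $W\ge0$, $W\not\equiv0$ and equality holds, then $W>0$ on $J_v$.
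\end{lemma}

\begin{proof}
By \eqref{eq:Poincare} and Cauchy--Schwarz, $\lambda(v)\ge1-v>0$. For $U\in C_c^\infty(J_v)$, Lemma \ref{lem:energy} gives
\[
E_\tau(U)=\int\bigl(U''^2+\kappa U'^2\bigr)d\gamma\ge\bigl(\lambda(v)+\kappa\bigr)\lambda(v)\int U^2\,d\gamma .
\]
Since $q\le2$, this shows that $\Gamma>0$.

Suppose first that $W\in C_c^\infty(J_v)$. Then $U$ vanishes near $a$ and is constant near $\infty$. Cutting $U$ off near $\infty$ and using the definition of $\Gamma$, we obtain \eqref{eq:halfline}. A general $W$ is a limit in $W^{1,2}(J_v,\gamma)$ of such functions. Their primitives converge pointwise to $U$, so \eqref{eq:halfline} follows from Fatou's lemma.

Now let $W\ge0$ give equality, and let $0\le\eta\in C_c^\infty(J_v)$. Replacing $W$ by $W+\varepsilon\eta$ with $\varepsilon>0$ does not decrease the right-hand side of \eqref{eq:halfline}. Therefore
\[
\int_{J_v}\bigl(W'\eta'+\kappa W\eta\bigr)d\gamma\ge0 .
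\]
Thus $-W''+tW'+|\kappa|W\ge0$ in the weak sense, and the strong maximum principle gives $W\equiv0$ or $W>0$ on $J_v$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We begin with an interval that lies at the end of a needle.

\begin{proposition}\label{prop:end}
Let $m$ be a needle on $A$, let $b\in A$, and suppose that $B=A\cap(b,\infty)$ has $m(B)=v$. Let $f,w$ be locally absolutely continuous on $\{b\}\cup B$, with
\[
f(b)=w(b)=0,\qquad |f'|\le w,\qquad w,w'\in L^2(B,m).
\]
Then
\begin{equation}\label{eq:end}
\int_B\bigl(w'^2+\kappa w^2\bigr)dm\ge\Gamma\Bigl(\int_B|f|^q\,dm\Bigr)^{2/q}.
\end{equation}
If $f\not\equiv0$ and equality holds, then $m$ is Gaussian and $|f'|=w$ almost everywhere in $B$.
\end{proposition}

\begin{proof}
Let $T$ be the map of Lemma \ref{lem:contraction}. Since $m(B)=v$, we have $T(a)=b$. Put $W=w\circ T$ and $U(t)=\int_a^tW$. Since $T'\le1$,
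\[
\int_{J_v}W'^2\,d\gamma\le\int_Bw'^2\,dm,\qquad
\int_{J_v}W^2\,d\gamma=\int_Bw^2\,dm,
\]
and
\begin{equation}\label{eq:primitive}
|f(T(t))|\le\int_a^t|f'\circ T|\,T'\le\int_a^tW=U(t).
\end{equation}
Hence \eqref{eq:end} follows from Lemma \ref{lem:halfline}, whatever the sign of $\kappa$.

Suppose that $f\not\equiv0$ and equality holds. Then $W\not\equiv0$ gives equality in \eqref{eq:halfline}, so $W>0$ on $J_v$. Moreover \eqref{eq:primitive} is an equality for all $t$, so $|f'\circ T|\,T'=W$ almost everywhere. As $|f'\circ T|\le W$ and $T'\le1$, this forces $T'=1$ on $J_v$ and $|f'|=w$ almost everywhere in $B$. By Lemma \ref{lem:contraction}, $m$ is Gaussian.
\end{proof}

The following elementary lemma reduces every interval to this case.

\begin{lemma}[Cutting]\label{lem:cut}
Let $m$ be a needle on $A$, and let $B\subset A$ be an open interval with $0<m(B)\le v$. Up to one point, $B$ is the disjoint union of at most two open intervals $B_i$ with the following property. There is an open interval $A_i$ with $B_i\subset A_i\subset A$ and
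\[
m(B_i)=v\,m(A_i),
\]
such that one endpoint of $B_i$ is an endpoint of $A_i$, while the other is an endpoint of $B$ and lies in $A_i$.
\end{lemma}

\begin{proof}
Write $B=(b,d)$ and $\sigma=m(B)$. Let $\ell_1$ and $\ell_2$ be the masses of the parts of $A$ to the left and to the right of $B$, so that $\ell_1+\ell_2=1-\sigma>0$. Put
\[
\sigma_i=\frac{\sigma\,\ell_i}{1-\sigma},\qquad i=1,2.
\]
Then $\sigma_1+\sigma_2=\sigma$. Choose $e\in[b,d]$ such that $B_1=(b,e)$ and $B_2=(e,d)$ have masses $\sigma_1$ and $\sigma_2$, and discard $B_i$ if $\ell_i=0$. Since $\sigma\le v$,
\[
\frac{1-v}{v}\,\sigma_i\le\ell_i .
\]
We can therefore extend $B_1$ to the left of $b$, and $B_2$ to the right of $d$, by adding the masses $\frac{1-v}{v}\sigma_1$ and $\frac{1-v}{v}\sigma_2$ inside $A$. The extended intervals $A_i$ have masses $\sigma_i/v$.
\end{proof}

We can now prove the estimate on a whole needle. It is written in an additive form, so that it can be summed over intervals and integrated over needles.

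\begin{proposition}\label{prop:key}
Let $m$ be a needle on $A$. Let $f,w$ be locally absolutely continuous on $A$, with $|f'|\le w$ and $f,w,w'\in L^2(m)$. Suppose that the open set $G=\{|f|+w>0\}$ has $m(G)\le v$. Then
\begin{equation}\label{eq:key}
\int_A\bigl(w'^2+\kappa w^2\bigr)dm\ge\Gamma\left[\frac2q\int_A|f|^q\,dm-\Bigl(\frac2q-1\Bigr)\frac{m(G)}{v}\right].
\end{equation}
If $f\not\equiv0$ and equality holds, then $m$ is Gaussian, $G$ is a half-line with $m(G)=v$, and $|f'|=w$ almost everywhere.
\end{proposition}

\begin{proof}
For a Borel set $B\subset G$, put
\[
\mathcal D(B)=\int_B\left[w'^2+\kappa w^2-\frac{2\Gamma}{q}|f|^q+\Bigl(\frac2q-1\Bigr)\frac\Gamma v\right]dm .
\]
Outside $G$ we have $f=w=0$, and $w'=0$ almost everywhere. So \eqref{eq:key} says that $\mathcal D(G)\ge0$.

Apply Lemma \ref{lem:cut} to each component of $G$, and consider one of the resulting pairs $B_i\subset A_i$. The endpoint of $B_i$ that lies in $A_i$ does not belong to $G$, so $f$ and $w$ vanish there. The measure $m_i=m|_{A_i}/m(A_i)$ is a needle with $m_i(B_i)=v$. After a reflection if necessary, Proposition \ref{prop:end} applies to $m_i$ and the restrictions of $f,w$ to $B_i$. With $x=\int_{B_i}|f|^q\,dm_i$, it gives
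\begin{equation}\label{eq:piece}
\int_{B_i}\bigl(w'^2+\kappa w^2\bigr)dm_i\ge\Gamma x^{2/q}\ge\Gamma\left[\frac2q\,x-\Bigl(\frac2q-1\Bigr)\right],
\end{equation}
where the last step is the convexity of $x^{2/q}$. Multiplying by $m(A_i)=m(B_i)/v$, we get $\mathcal D(B_i)\ge0$. The intervals $A_i$ may overlap, but the intervals $B_i$ are disjoint and cover $G$ up to a countable set. Summing over them proves \eqref{eq:key}.

If equality holds, then $\mathcal D(B_i)=0$ for every piece. Choose a piece on which $f\not\equiv0$. By \eqref{eq:piece} it gives equality in Proposition \ref{prop:end}. Hence $m_i$ is Gaussian and $|f'|=w$ almost everywhere in $B_i$. In particular $A_i=\R$, so $A=A_i$ and $m=m_i$. Thus $B_i$ is a half-line with $m(B_i)=v$, and $m(G)\le v$ gives $G=B_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u\in H^2_0(\Omega)$ with $\|u\|_{L^q(\mu)}=1$. Fix Borel representatives of $u$, $\nabla u$ and $\nabla^2u$, and put
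\[
S=\{u\ne0\},\qquad s=\mu(S)\in(0,v].
\]
Apply Theorem \ref{thm:needle} to $S$, and set
\[
f_\alpha=u\circ c_\alpha,\qquad w_\alpha=|\nabla u|\circ c_\alpha .
\]

We first check that Proposition \ref{prop:key} applies on almost every needle. Choose $u_j\in C_c^\infty(\Omega)$ with $\sum_j\|u_j-u\|_{H^2}^2<\infty$. By Lemma \ref{lem:energy} and (i), for almost every $\alpha$ the restrictions of $u_j$, $\nabla u_j$ and $\nabla^2u_j$ to $c_\alpha$ converge in $L^2(m_\alpha)$ to those of $u$, $\nabla u$ and $\nabla^2u$. In a parallel frame along $c_\alpha$, the function $u_j\circ c_\alpha$ and the components of $\nabla u_j\circ c_\alpha$ therefore converge in $W^{1,2}_{\mathrm{loc}}(A_\alpha)$. Hence $f_\alpha$ and $w_\alpha$ have locally absolutely continuous representatives, and
\[
f_\alpha'=\langle\nabla u,c_\alpha'\rangle,\qquad |f_\alpha'|\le w_\alpha,\qquad |w_\alpha'|\le|\nabla^2u|\circ c_\alpha .
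\]
Since $\nabla u=0$ almost everywhere on $\{u=0\}$, the set $G_\alpha=\{|f_\alpha|+w_\alpha>0\}$ agrees with $c_\alpha^{-1}(S)$ up to a null set. By (ii), $m_\alpha(G_\alpha)=s\le v$.

Lemma \ref{lem:energy}, (i) and Proposition \ref{prop:key} now give
\begin{equation}\label{eq:chain}
\begin{aligned}
E_\tau(u)&\ge\int_M\bigl(|\nabla^2u|^2+\kappa|\nabla u|^2\bigr)d\mu\\
&\ge\int_{\mathcal Q}\int_{A_\alpha}\bigl(w_\alpha'^2+\kappa w_\alpha^2\bigr)dm_\alpha\,d\nu(\alpha)\\
&\ge\Gamma\left[\frac2q-\Bigl(\frac2q-1\Bigr)\frac sv\right]\ge\Gamma .
\end{aligned}
\end{equation}
This proves \eqref{eq:main}.

Suppose next that $\Gamma_{\tau,q}(\Omega)=\Gamma$. By Lemma \ref{lem:existence} we may choose $u$ with $E_\tau(u)=\Gamma$. Then \eqref{eq:chain} shows that equality holds in \eqref{eq:key} on almost every needle. Moreover $f_\alpha\not\equiv0$, because $m_\alpha(\{f_\alpha\ne0\})=s>0$. By Proposition \ref{prop:key}, $s=v$, and for almost every $\alpha$ the needle $m_\alpha$ is Gaussian, $G_\alpha$ is a half-line, and
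\begin{equation}\label{eq:parallel}
|\langle\nabla u,c_\alpha'\rangle|=|\nabla u|\qquad\text{almost everywhere along }c_\alpha .
\end{equation}

Let $h_0=h-\int_Mh\,d\mu$. A Gaussian needle has variance one, so (i) and (iii) give
\[
\int_Mh_0^2\,d\mu\ge1\ge\int_M|\nabla h_0|^2\,d\mu .
\]
Thus $h_0$ gives equality in \eqref{eq:Poincare}, and $|\nabla h_0|=1$ almost everywhere. It follows that $\Delta_\phi h_0=-h_0$ in the weak sense. Hence $h_0$ is smooth and $|\nabla h_0|\equiv1$. By \eqref{eq:Bochner} and \eqref{eq:curvature},
\[
0=|\nabla^2h_0|^2-1+\Ric_\phi(\nabla h_0,\nabla h_0)\ge|\nabla^2h_0|^2 .
\]
So $\nabla h_0$ is a parallel unit vector field. As $M$ is complete, its flow identifies $M$ isometrically with $\R\times M'$, where $M'$ is connected and $h_0=t$. The equation $\Delta_\phi t=-t$ becomes $\partial_t\phi=t$, that is, $\mu=\gamma\otimes\mu'$.

By (iii), $c_\alpha'=\partial_t$. Hence the needles are lines $\R\times\{y\}$, and \eqref{eq:parallel} shows that $u$ depends only on $t$. Up to a null set, $S$ is therefore the product of a half-line of measure $v$ with $M'$. After replacing $t$ by $-t$ if necessary, $S=J_v\times M'$. Since $u=0$ almost everywhere outside $\Omega$ and $\mu(\Omega)=v$, the set $\Omega$ agrees with $J_v\times M'$ up to a null set.

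Conversely, consider such a product, and let $\Delta'$ be the weighted Laplacian of $(M',g',\mu')$. By essential self-adjointness there are $\chi_j\in C_c^\infty(M')$ with $\chi_j\to1$ and $\Delta'\chi_j\to0$ in $L^2(\mu')$. Integrating by parts, also $\nabla\chi_j\to0$ in $L^2(\mu')$. The test functions $U(t)\chi_j(y)$ with $U\in C_c^\infty(J_v)$ give $\Gamma_{\tau,q}(J_v\times M')\le\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Let $\rho\ge0$ be bounded and measurable on $J_v$, and let $U$ solve $U^{(k)}=\rho$ with $U(a)=\dots=U^{(k-1)}(a)=0$. Then
\begin{equation}\label{eq:higher-halfline}
\int_{J_v}\rho^p\,d\gamma\ge C_{k,p}(v)\int_{J_v}U^p\,d\gamma .
\end{equation}
Indeed, if $\rho\in C_c^\infty(J_v)$, then $U$ vanishes near $a$ and is a polynomial near $\infty$, so it can be cut off. The general case follows by approximation in $L^p(\gamma)$ and Fatou's lemma.

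Apply Theorem \ref{thm:needle} to $S=\Omega$, and fix a needle. The function $f=u\circ c_\alpha$ is smooth and vanishes outside the open set $G=c_\alpha^{-1}(\Omega)$, which has mass $v$. Since $c_\alpha$ is a unit speed geodesic, $|f^{(k)}|\le|\nabla^ku|\circ c_\alpha$.

Cut each component of $G$ by Lemma \ref{lem:cut}, and consider a pair $B_i\subset A_i$. We may assume that the endpoint of $B_i$ in $A_i$ is the left one. The function $f$ vanishes near this point, because the support of $u$ is a compact subset of $\Omega$. Let $T$ be the contraction onto the normalized restriction of $m_\alpha$ to $A_i$, so that $T(J_v)=B_i$, and take $\rho=|f^{(k)}\circ T|$. Repeating \eqref{eq:primitive} $k$ times, we find
\[
|f^{(j)}\circ T|\le U^{(j)}\quad\text{on }J_v,\qquad j=k-1,\dots,0.
\]
Hence \eqref{eq:higher-halfline} gives
\[
\int_{B_i}|f^{(k)}|^p\,dm_\alpha\ge C_{k,p}(v)\int_{B_i}|f|^p\,dm_\alpha .
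\]
Summing over the pieces and integrating over the needles proves the inequality.

For a half-space in Gauss space, optimality follows from the test functions $U(x_1)\chi(x'/R)$ as $R\to\infty$, where $\chi\in C_c^\infty(\R^{n-1})$ equals one near the origin.
\end{proof}

\appendix
\section{Existence of minimizers}\label{app:existence}

The proof below uses inequality \eqref{eq:main}, but not its equality case.

\begin{lemma}\label{lem:existence}
There is $u\in H^2_0(\Omega)$ with $\|u\|_{L^q(\mu)}=1$ and $E_\tau(u)=\Gamma_{\tau,q}(\Omega)$.
\end{lemma}

\begin{proof}
Letting $\tau$ decrease to $-1-\lambda(v)$ in \eqref{eq:main}, we obtain
\[
\int_M(\Delta_\phi u)^2\,d\mu\ge\bigl(1+\lambda(v)\bigr)\int_M|\nabla u|^2\,d\mu,
\qquad u\in H^2_0(\Omega).
\]
Together with \eqref{eq:main} for $q=2$, this shows that for each $\tau>-1-\lambda(v)$ the quadratic form $E_\tau$ is equivalent to $\|\cdot\|_{H^2}^2$ on $H^2_0(\Omega)$. In particular it is weakly lower semicontinuous.

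Let $u_j$ be a minimizing sequence with $\|u_j\|_{L^q(\mu)}=1$. By Rellich's theorem on compact subsets of $M$, a subsequence converges to some $u$ weakly in $H^2_0(\Omega)$ and almost everywhere. By \eqref{eq:LSI}, the functions $u_j^2$ are uniformly integrable. Since $\mu$ is finite, $u_j\to u$ in $L^2(\mu)$, and hence in $L^q(\mu)$. Therefore $\|u\|_{L^q(\mu)}=1$, and $u$ is a minimizer.
\end{proof}

\end{document}
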